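\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\aaa}{\mathfrak{a}}\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\HH}{H}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\title{Borel stability below the rank over arbitrary commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that over any commutative ring $R$, a finite-index congruence subgroup of $\Sp_{2n}(R)$ has the same rational homology as $\Sp_{2n}(R)$ in all degrees less than $n$. The same holds for every simply connected Chevalley group of rank $n$, and with algebraic coefficients. No stable range condition is needed, and the bound is sharp in every type.
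\end{abstract}

\section{Introduction}

Borel \cite{Borel} discovered that in low degrees the rational homology of an arithmetic group is unaffected by passing to a subgroup of finite index. His proof is analytic, but the statement makes sense over any commutative ring.

\begin{definition*}
By a \emph{Chevalley group} we mean a simply connected Chevalley--Demazure group scheme $G$ with irreducible root system of rank $n\geq2$, such as $\Sp_{2n}$ or $\SL_{n+1}$. For an ideal $\aaa$ of a commutative ring $R$, we write $G(R,\aaa)$ for the kernel of $G(R)\to G(R/\aaa)$.
\end{definition*}

Charney \cite{Charney} found an algebraic approach to Borel's theorem for general linear groups, and Cohen carried it over to symplectic groups.

\begin{theorem*}[Cohen {\cite[Theorem 5.1]{Cohen}}]
If $R$ satisfies the symplectic stable range condition $SpSR_k$ and $R/\aaa$ is finite, then $\HH_m(\Sp_{2n}(R,\aaa);\Q)\to\HH_m(\Sp_{2n}(R);\Q)$ is an isomorphism for $n\geq 2m+2k+4$.
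\end{theorem*}

Putman \cite[Theorem C]{Putman} later treated $\GL_n$ with twisted coefficients, and remarked that he expected a symplectic analogue. His range also has slope $2$ and depends on the stable rank. Ranges of slope $1$ are known for arithmetic groups. Over number rings they are due to Li and Sun \cite{LiSun}, using automorphic forms, and to Bader and Sauer \cite{BaderSauer}, using unitary cohomology and filling functions. Over function fields they are due to Harder \cite{Harder}. These proofs realize the group as a lattice, which is not possible for a general ring.

We remove the hypothesis on $R$ and obtain the optimal range (Theorems \ref{thm:borel} and \ref{thm:sharp}).

\begin{theorem*}[Borel stability below the rank]
Let $G$ be a Chevalley group of rank $n$, let $R$ be any commutative ring, and let $\aaa$ be an ideal with $R/\aaa$ finite. Then
\[\HH_m(G(R,\aaa);\Q)\longrightarrow\HH_m(G(R);\Q)\]
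is an isomorphism for all $m<n$. For every $G$ there are $R$ and $\aaa$ for which this fails when $m=n$.
\end{theorem*}

The same range holds with coefficients in an algebraic representation of any degree. It also holds for many non-congruence subgroups, including every finite-index subgroup of $\Sp_{2n}(\Z[x_1,\dots,x_d])$. Combining the theorem with work of Sierra and Wahl \cite{SW}, we lower the slope of rational homological stability for the groups $\Sp_{2n}(R,\aaa)$ from Cohen's $2$ to $3/2$ (Corollary \ref{cor:stab}). Our proof needs characteristic zero and finite index. It does not address the cases of Cohen's stability theorem \cite[Theorem 4.4]{Cohen} in which the coefficients have positive characteristic or $R/\aaa$ is infinite.

Unlike the arguments of Charney, Cohen and Putman, ours does not pass through homological stability. We prove directly that $\HH_m(G(R);V)=0$ for $m<n$ and suitable representations $V$ with finite image. These groups turn out to be retracts of the equivariant homology of a complex built from the coinvariants of $V$ under unipotent subgroups. This complex can be built over a single localization of $R$, which is why no stable range condition appears. Its homology vanishes below degree $n$ because an ``antipodal'' self-map is both a strict contraction and homotopic to the identity.

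Several ingredients have precedents. Unipotent subgroups play a related role in \cite{Charney,Cohen}, and their coset complexes occur in Wagoner's approach to $K$-theory \cite{Wagoner}. The relation in Lemma \ref{lem:contract}(a) and the antipodal map were suggested by the hyperbolic sheaves of Kapranov and Schechtman \cite{KS}. The results of \S\ref{sec:local} extend the Solomon--Tits theorem, and von Heydebreck's theorem on opposition complexes \cite{vH}, from fields to local rings. For the Tits complex of type $A$ this was done by Scalamandre \cite{Sca}. A reduction to Levi subgroups is used to prove vanishing below the rank in \cite{BBBS}. Our use of localization follows Suslin \cite{Suslin} and Voronetsky \cite{Vor}.

\paragraph{Outline.} \S\ref{sec:fans} sets up homology with coefficients on a fan and proves the contraction lemma. \S\ref{sec:generic} deduces a generic vanishing theorem from five assumptions. \S\ref{sec:local} establishes the connectivity of the complexes we need, and \S\ref{sec:chev} checks the five assumptions for Chevalley groups. \S\ref{sec:borel} derives Borel stability and shows that it is sharp.

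\section{Homology of fans}\label{sec:fans}

All chain complexes are over $\Q$ or $\mathbb C$. A complex is \emph{$n$-connective} if its homology vanishes in degrees less than $n$. A complex with a finite filtration whose quotients are $n$-connective is itself $n$-connective, and connectivities add under tensor products.

A finite set of linear hyperplanes cuts a real vector space $E$ into relatively open cones. These are called \emph{faces}, and together they form a \emph{fan}. The open faces are \emph{chambers}. Write $F\leq K$ if $F\subset\overline K$. The \emph{Tits product} $KF$ is the face containing $k+\epsilon f$ for $k\in K$, $f\in F$ and small $\epsilon>0$. Thus the equation of a hyperplane has the same sign on $KF$ as on $K$, unless it vanishes on $K$, in which case it has the same sign as on $F$. The product is associative, $K\leq KF$, and $KF=F$ when $K\leq F$. The fan is \emph{simplicial} if each face is spanned by linearly independent rays.

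\begin{definition*}
Orient the faces, and let $[F:F']$ be the incidence numbers. Suppose we are given vector spaces $\cM_F$ and compatible maps $\cM_F\to\cM_{F'}$ for $F'\leq F$. For a locally closed union of faces $Y$, put
\[C(Y;\cM_\bullet)=\bigoplus_{F\subset Y}\cM_F,\]
with $\cM_F$ in degree $\dim F$. The differential is $\partial(v\otimes F)=\sum[F:F']\,v\otimes F'$, where faces outside $Y$ are discarded.
\end{definition*}

With constant coefficients this computes the Borel--Moore homology of $Y$. So the homology is concentrated in degree $\dim Y$ if $Y$ is relatively open and convex, and it vanishes if $Y$ is the closure of a non-minimal face. It follows that subdividing the fan, and pulling back the coefficients, does not change the homology.

We need a form of Witt's identity (compare \cite{AM}).

\begin{lemma}\label{lem:witt}
If $F'\leq F$ are faces of a simplicial fan, then as formal sums of faces
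\[\sum_{K\geq -F'}(-1)^{\dim K}KF=\sum_{K\geq -F}(-1)^{\dim K}K.\]
\end{lemma}

\begin{proof}
A face $H$ occurring on either side satisfies $H\geq -F'$ and $F\subset\operatorname{span}H$. Fix such an $H$, and write a point of $F$ as $\sum c_vv$, where $v$ runs over generators of the rays of $H$. The signs of the $c_v$ are constant on $F$. Since $F'\subset\overline F$, we have $c_v<0$ when $v$ spans a ray of $-F'$. A face $K\leq H$ satisfies $KF=H$ exactly when its rays include all those with $c_v\leq0$, and then $K\geq-F'$ automatically. The alternating sum over these $K$ is zero unless all $c_v\leq 0$, that is, unless $H\geq-F$. In that case it is $(-1)^{\dim H}$.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $V$ be a finite-dimensional Hilbert space. For each face $F$ of a simplicial fan on $E$, let $p_F$ be the orthogonal projection onto a subspace $V_F\subset V$, with $V_0=V$. Suppose that
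\begin{itemize}
\item[(a)] $p_Kp_F=p_{KF}\,p_F$ for all $K,F$;
\item[(b)] $V_F\cap V_{-F}=0$ for all $F\neq0$.
\end{itemize}
Then $V_F\subset V_{F'}$ for $F'\leq F$, and the complex $C=C(E;V_\bullet)$ has no homology in positive degrees.
\end{lemma}

\begin{proof}
The inclusions follow from (a) with $K=F'$. Put $S_F=\sum_{K\geq F}(-1)^{\dim K}p_K$ and $S=S_0$. By (a) and Lemma \ref{lem:witt} with $F'=0$,
\begin{equation}\label{eq:S}
Sv=S_{-F}\,v\in V_{-F}\qquad(v\in V_F).
\end{equation}
Let $a(F)$ denote the face $-F$ with the orientation carried over from $F$ by $-1$. Then $\phi(v\otimes F)=Sv\otimes a(F)$ defines a chain map $C\to C$. Give $C$ the direct sum inner product. It suffices to show that $\|\phi\|<1$ in positive degrees and that $\phi$ is homotopic to the identity.

\emph{The norm.} We claim that (a) alone implies $\|S\|\leq1$. This is clear if $E=0$, and we induct on $\dim E$. For $F\neq0$, the faces $K\geq -F$ form a simplicial fan on $E/\operatorname{span}F$, and the corresponding $p_K$ satisfy (a) on $V_{-F}$. By induction and \eqref{eq:S},
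\begin{equation}\label{eq:norm}
\|Sv\|\leq\|p_{-F}v\|\qquad(v\in V_F,\ F\neq0).
\end{equation}
In particular $\|\phi\|\leq1$ on $C_1$. The surjection $\partial\colon C_1\to V'=\sum_{F\neq0}V_F$ intertwines $\phi$ and $S$, so the eigenvalues of $S$ on $V'$ have modulus at most $1$. On the orthogonal complement of $V'$, the operator $S$ is the identity. Since $S$ is self-adjoint, the claim follows. Now \eqref{eq:norm} and (b) give $\|\phi\|<1$ on $C_j$ for $j>0$.

\emph{The homotopy.} Let $\cA_F$ be the direct sum of the complexes $C(\overline K;\Q)$ over all faces $K$ with $KF=K$. Write its generators as $(K,J)$ with $J\leq K$. The summands with $K\neq0$ are acyclic, so $\cA_F$ is acyclic if $F\neq0$. For $F'\leq F$ there are compatible chain maps
\[r_F\colon\cA_{F'}\to\cA_F,\qquad(K,J)\mapsto(KF,J).\]
Define
\[z_F=(F,F)-\sum_{K\geq-F}(-1)^{\dim K}(K,a(F))\in\cA_F.\]
Lemma \ref{lem:witt} gives $\partial z_F=\sum[F:F']\,r_Fz_{F'}$. Also $z_0$ lies in the summands with $K\neq0$, so it is a boundary. By induction on $\dim F$ we can therefore choose $h_F\in\cA_F$ with
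\[\partial h_F=z_F-\sum[F:F']\,r_Fh_{F'},\]
since the right side is a cycle. A vector $v\in V_F$ defines chain maps $e_v\colon\cA_{F'}\to C$ for $F'\leq F$ by $(K,J)\mapsto p_Kv\otimes J$, and $e_vr_F=e_v$ by (a). Hence $h(v\otimes F)=e_v(h_F)$ satisfies $\partial h+h\partial=1-\phi$.
\end{proof}

\section{A generic vanishing theorem}\label{sec:generic}

A group acts \emph{nilpotently} on a module if the module has a finite invariant filtration with trivial action on the quotients.

Let a group $\Gamma$ act on a poset $\cO$ with least element $0$ and with a strictly increasing function $d\colon\cO\to\{0,\dots,n\}$. Suppose that each $x\in\cO$ is assigned a subposet $\cF_x\subset\cO$ containing $0$ and a subgroup $N_x\subset\Gamma$. We require that both increase with $x$, that $\cF_{\gamma x}=\gamma\cF_x$ and $N_{\gamma x}=\gamma N_x\gamma^{-1}$, and that $N_0=1$.

Let $M$ be a $\Q\Gamma$-module, and let $V$ be a finite-dimensional complex representation of $\Gamma$ with finite image. Choose an invariant inner product on $V$. Let $p_x$ be the average over the image of $N_x$. This is the orthogonal projection onto $V_x=V^{N_x}$.

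\begin{theorem}\label{thm:generic}
Suppose that for every $x\in\cO$:
\begin{enumerate}
\item $\widetilde\HH_i(\cO_{>x};\Q)=0$ for $i<n-d(x)-1$;
\item $\cF_x$ is identified with the poset of faces of a simplicial fan of dimension $d(x)$;
\item $N_x$ is nilpotent and acts nilpotently on $M$;
\item $p_yp_z=p_{yz}p_z$ for $y,z\in\cF_x$;
\item $V_y\cap V_{-y}=0$ for $0\neq y\in\cF_x$.
\end{enumerate}
Then $\HH_m(\Gamma;V\otimes M)=0$ for $m<n$.
\end{theorem}

We first recall a standard fact.

\begin{lemma}\label{lem:nilp}
Let $N$ be a nilpotent group acting nilpotently on a $\Q N$-module $M$. If $V'$ is a finite-dimensional complex representation of $N$ with finite image and no invariants, then $\HH_*(N;V'\otimes M)=0$.
\end{lemma}

\begin{proof}
By filtering $M$ we reduce to $M=\Q$. We may take $V'$ irreducible, and we induct on the nilpotency class. If an element of the center $Z$ acts by a scalar $c\neq1$, then it acts on homology both by $c$ and by $1$, so the homology vanishes. Otherwise $V'$ is a representation of $N/Z$. The terms $\HH_p(N/Z;V')\otimes\HH_q(Z;\Q)$ of the Hochschild--Serre spectral sequence then vanish by induction.
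\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For a covariant functor $\cM$ from a poset $\mathcal P$ to chain complexes, let
\[N_*(\mathcal P;\cM)=\bigoplus_{y_0<\dots<y_q}\cM(y_0)\]
be the usual total complex of the nerve. For a $\Gamma$-equivariant functor $\cM$ on $\cO$, set
\[\cK(\cM)=N_*\bigl(\cO;\ x\mapsto N_*(\cF_x;\cM)\bigr).\]
This is a complex of $\Gamma$-modules containing $\cM(0)$, and $\cK$ preserves quasi-isomorphisms.

\paragraph{Connectivity.} Let $\mathcal V$ be the functor $y\mapsto V_y$, with maps $p_{y'}\colon V_y\to V_{y'}$ for $y\leq y'$. We show that $\cK(\mathcal V)$ is $n$-connective.

Filter $N_*(\cF_x;\mathcal V)$ by the dimension of the face $y_0$. The poset $(\cF_x)_{>y}$ is a sphere of dimension $d(x)-\dim y-1$. So the homology is computed by the dual cell complex, which has $\bigoplus_{\dim y=j}V_y$ in degree $d(x)-j$ and differential $\sum[y':y]\,p_{y'}$. This is the adjoint of the complex in Lemma \ref{lem:contract}. By assumptions 2, 4 and 5, it follows that $N_*(\cF_x;\mathcal V)$ is $d(x)$-connective.

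Next filter $\cK(\mathcal V)$ by $d(x_0)$. The quotients are sums of complexes
\[N_*(\cF_x;\mathcal V)\otimes\widetilde C_{*-1}(\cO_{>x};\Q).\]
These are $n$-connective by assumption 1.

\paragraph{Retraction.} Let $B$ be a free resolution of $\Q$ over $\Q\Gamma$. Consider the equivariant functors and maps
\[\underbrace{B\otimes V_y\otimes M}_{\cM_1(y)}\longrightarrow\underbrace{(B\otimes V_y\otimes M)_{N_y}}_{\cM_2(y)}\xleftarrow{\ p_y\ }\underbrace{(B\otimes V\otimes M)_{N_y}}_{\cM_3(y)}.\]
All three take the value $B\otimes V\otimes M$ at $y=0$. We thus obtain compatible maps to hyperhomology,
\[\iota_i\colon\HH_m(\Gamma;V\otimes M)\longrightarrow\mathbb H_m(\Gamma;\cK(\cM_i)).\]

Let $m<n$. The complex $\cK(\cM_1)=B\otimes\cK(\mathcal V)\otimes M$ is $n$-connective, so $\iota_1=0$, and hence $\iota_2=0$. By assumption 3 and Lemma \ref{lem:nilp} applied to $\ker p_y$, the map $\cM_3\to\cM_2$ is a quasi-isomorphism. Hence $\iota_3=0$.

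On the other hand, the projections $\cM_3(y)\to(B\otimes V\otimes M)_\Gamma$ assemble into a $\Gamma$-invariant chain map on $\cK(\cM_3)$. This induces
\[\mathbb H_m(\Gamma;\cK(\cM_3))\to\HH_m(\cK(\cM_3)_\Gamma)\to\HH_m\bigl((B\otimes V\otimes M)_\Gamma\bigr)=\HH_m(\Gamma;V\otimes M),\]
which is a left inverse of $\iota_3$. So $\HH_m(\Gamma;V\otimes M)=0$.
\end{proof}

\section{Coset complexes over local rings}\label{sec:local}

In this section $A$ is a commutative local ring with maximal ideal $\mm$ and residue field $k$. We let $G$ be any split reductive group, with a split maximal torus $T$ of dimension $n$, roots $\Phi$, and root homomorphisms $x_\alpha$. We use the same symbol for a group scheme and its group of $A$-points.

The roots cut $E=X_*(T)\otimes\mathbb R$ into a fan $\Sigma$. A cocharacter in a face $F$ determines a parabolic subgroup $P_F=L_F\ltimes U_F$. The roots of $P_F$, $L_F$ and $U_F$ are those that are nonnegative, zero and positive on $F$, respectively. We use the following standard facts (see \cite[\S\S4--5]{Conrad}).
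\begin{itemize}
\item If $F'\leq F$, then $L_F\subset L_{F'}$, $P_F\subset P_{F'}$ and $U_{F'}\subset U_F$.
\item Multiplication $U_{-F}\times P_F\to G$ is an open immersion.
\item Each of $U_K$, $U_K\cap L_F$ and $U_K\cap P_F$ is, as a scheme, the product in any order of the root subgroups it contains.
\item $L_F\cap P_K=L_{KF}\ltimes(L_F\cap U_K)$ and $U_{KF}=U_K\rtimes(L_K\cap U_F)$.
\end{itemize}
The group $L_F$ is again split reductive with torus $T$. The faces of its fan $\Sigma_F$ correspond to the faces $K\geq F$ of $\Sigma$, preserving dimension and incidence. The parabolic and Levi subgroups of $L_F$ attached to $K$ are $L_F\cap P_K$ and $L_K$.

\begin{lemma}\label{lem:thick}
Let $D$ be a chamber, and let $U\subset U_D$ be a subgroup of the form $\prod_{\alpha(D)>0}x_\alpha(J_\alpha)$, where the $J_\alpha$ are ideals and the roots are ordered by increasing height. Let $Q_\bullet$ be either $L_\bullet$ or $P_\bullet$. If $Y$ is a relatively open convex union of faces, then
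\[C(U,Y):=C\bigl(Y;\Q[U/(U\cap Q_\bullet)]\bigr)\]
is $(\dim Y)$-connective.
\end{lemma}

\begin{proof}
Induct on the number of nonzero $J_\alpha$. If $U=1$, the coefficients are constant and the claim holds. Otherwise let $\alpha$ be the first root with $J_\alpha\neq0$. Put $X=x_\alpha(J_\alpha)$, and let $U'$ be the product of the remaining factors, so that $U=U'\rtimes X$.

Let $Y'$ be the union of the faces $F\subset Y$ for which $\alpha$ is a root of $Q_F$. It is the closed subset of $Y$ where $\alpha=0$ (for $L_\bullet$) or where $\alpha\geq0$ (for $P_\bullet$). The group $U\cap Q_F$ equals $(U'\cap Q_F)\rtimes X$ for $F\subset Y'$, and equals $U'\cap Q_F$ otherwise. For $F\subset Y'$, multiplication gives bijections
\[U'/(U'\cap Q_F)\times X\to U/(U'\cap Q_F),\]
compatible with the face maps. So there is an exact sequence
\[0\to C(U',Y')\otimes\ker(\Q[X]\to\Q)\to C\bigl(Y;\Q[U/(U'\cap Q_\bullet)]\bigr)\to C(U,Y)\to0.\]

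The middle term is a sum of copies of $C(U',Y)$, so it is $(\dim Y)$-connective. The set $Y'$ is made up of $Y\cap\{\alpha=0\}$ and possibly $Y\cap\{\alpha>0\}$. Each of these is empty, or is relatively open and convex of dimension at least $\dim Y-1$. So the left term is $(\dim Y-1)$-connective, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:tits}
For every chamber $D$, the complexes $C(\overline D;\Q[G/P_\bullet])$ and $C(E;\Q[G/P_\bullet])$ are $n$-connective.
\end{theorem}

\begin{proof}
Let $I\subset G$ be the preimage of the Borel subgroup $P_D(k)$, and let $W$ be the Weyl group. For $F\leq D$, the Bruhat decomposition over $k$ gives $G=\bigsqcup_{w\in W/W_F}IwP_F$, and $IwP_F/P_F=I/(I\cap P_{wF})$. Every face of $\Sigma$ is conjugate to exactly one $F\leq D$. Therefore
\[C(\overline D;\Q[G/P_\bullet])\cong C\bigl(E;\Q[I/(I\cap P_\bullet)]\bigr).\]

For any face $F$, put
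\[I_F=I\cap U_{-F}=\prod_{\alpha(F)<0}x_\alpha(J_\alpha),\]
where $J_\alpha=A$ if $\alpha(D)>0$ and $J_\alpha=\mm$ otherwise. We claim that $I=I_F(I\cap P_F)$. Over $k$ we have $P_D=(P_D\cap U_{-F})(P_D\cap P_F)$, so any $g\in I$ reduces into the open subscheme $U_{-F}P_F$. As $A$ is local, $g=up$ with $u\in U_{-F}$ and $p\in P_F$. Uniqueness of this factorization over $k$ gives $u,p\in I$, proving the claim.

Let $Z_F$ be the subcomplex $C(E;\Q[I_F/(I_F\cap P_\bullet)])$. By the claim it contains every basis element lying over $F$. It is $n$-connective by Lemma \ref{lem:thick}, and $Z_{F'}\subset Z_F$ for $F'\leq F$. We can thus build a contracting homotopy $h$ in degrees less than $n$ by induction. If $c$ is a basis element over $F$ with $\dim F<n$, then $c-h\partial c$ is a cycle in $Z_F$, and we take $h(c)\in Z_F$ to bound it. This proves the first assertion, for all $G$.

For the second, filter $C(E;\Q[G/P_\bullet])$ by the number of hyperplanes separating the chamber $FD$ from $D$. Given a chamber $D'$, the faces $F$ with $FD=D'$ form an interval $F'\leq F\leq D'$. Here $F'$ is the face of $D'$ cut out by those of its walls that do not separate it from $D$. Since $P_{F'}/P_F=L_{F'}/(L_{F'}\cap P_F)$, this interval contributes a sum of copies of the first complex for the group $L_{F'}$. These are $n$-connective.
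\end{proof}

\begin{theorem}\label{thm:opp}
The complex $C(E;\Q[G/L_\bullet])$ is $n$-connective.
\end{theorem}

\begin{proof}
Form the complex
\[X=\bigoplus_F\ \bigoplus_{K\leq K'}\Q[G/(L_F\cap P_{K'})],\]
with the displayed summand in degree $\dim F+\dim K'-\dim K$. The differential is the usual signed sum of the boundary in $F$, the boundary in $K'$ and the coboundary in $K$. Terms violating $K\leq K'$ are discarded.

For fixed $F$ and $K'$, the complex in the variable $K$ is acyclic unless $K'$ is the minimal face. Hence $X$ is quasi-isomorphic to the subcomplex where $K=K'$ is minimal, which is $C(E;\Q[G/L_\bullet])$.

Now filter $X$ first by $\dim K$ and then by $\dim KF$. The quotients are sums of complexes $X_{K,H}$ with $H\geq K$, in which $K$ is fixed, $K'\geq K$, and $F$ ranges over the faces with $KF=H$. The union $Y$ of these $F$ is the face of $\Sigma_K$ containing $H$. So $Y$ is relatively open and convex, of dimension $\dim H$.

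For such $F$ and $K'$ we have $U_K\subset P_{K'}\subset P_K$, and so
\[L_F\cap P_{K'}=(L_H\cap P_{K'})(U_K\cap L_F).\]
The group $\Pi=L_HU_K$ acts on $L_H/(L_H\cap P_{K'})$ through $\Pi/U_K$. It also acts on $\Pi/L_H(U_K\cap L_F)=U_K/(U_K\cap L_F)$. The action on the product is transitive, with stabilizer $L_F\cap P_{K'}$. It follows that $X_{K,H}$ is a sum of copies of
\[\Bigl(\bigoplus_{K'\geq K}\Q[L_H/(L_H\cap P_{K'})]\Bigr)\otimes C\bigl(Y;\Q[U_K/(U_K\cap L_\bullet)]\bigr),\]
with degrees lowered by $\dim K$.

The first factor is obtained from the second complex of Theorem \ref{thm:tits}, for the group $L_H$, by subdividing $\Sigma_H$ into $\Sigma_K$. So it is $n$-connective. The second factor is $(\dim H)$-connective by Lemma \ref{lem:thick}. As $\dim H\geq\dim K$, each $X_{K,H}$ is $n$-connective.
\end{proof}

\section{Chevalley groups over commutative rings}\label{sec:chev}

From now on $G$ is a Chevalley group of rank $n\geq2$, with a fixed closed embedding $G\subset\SL_\nu$ over $\Z$. Let $G(R)^+$ be the subgroup of $G(R)$ generated by the root elements.

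\begin{definition*}
A $\Q[G(R)]$-module $M$ is \emph{admissible} if every subgroup of $G(R)$ that acts nilpotently on $R^\nu$ acts nilpotently on $M$.
\end{definition*}

Trivial modules are admissible, as are subquotients of $\Q\otimes(R^\nu)^{\otimes j}$. By Kolchin's theorem, so is any finite-dimensional algebraic representation of $G$ over a field of characteristic zero, pulled back along a homomorphism from $R$ to that field.

\begin{theorem}\label{thm:vanish}
Let $R$ be a commutative ring and $M$ an admissible module. Let $V$ be an irreducible complex representation of $G(R)$ with finite image, on which $G(R)^+$ acts nontrivially. Then $\HH_m(G(R);V\otimes M)=0$ for $m<n$.
\end{theorem}

\begin{proof}
The hypotheses pass to all sufficiently large finitely generated subrings of $R$, and homology commutes with direct limits. So we may assume that $R$ is Noetherian. Put $\Gamma=G(R)$, and let $\overline\Gamma$ be its finite image in $\GL(V)$.

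\paragraph{Localization.} The elements $s\in R$ such that $x_\alpha(sR)$ acts trivially on $V$ for every $\alpha$ form a proper ideal. Choose a maximal ideal $\mm$ containing it, and put $A=R_\mm$. Some $s_0\notin\mm$ annihilates the kernel of $R\to A$, and then $s_0R$ injects into $A$. Below, $s$ ranges over the multiples of $s_0$ outside $\mm$, ordered by divisibility.

The subgroups $sR\subset A$ form a basis of neighborhoods of $0$ for a ring topology on $A$. Hence $G(A)$ is a topological group, and morphisms of affine $A$-schemes of finite type are continuous on $A$-points. The subgroups
\[G_s=\{g\in G(A):g-1\text{ has entries in }sR\}\]
form a basis of neighborhoods of $1$. The map $G(R,sR)\to G_s$ is an isomorphism. Indeed, $sR$ injects into $A$, and the equations of $G$ are integral polynomials without constant term in the entries of $g-1$. We use this to regard $G_{s_0}$ as a subgroup of $\Gamma$, and we write $\rho\colon G_{s_0}\to\overline\Gamma$ for the resulting homomorphism.

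For a subgroup $Q\subset G(A)$, define
\[[Q]=\bigcap_s\rho(Q\cap G_s).\]
Since $\overline\Gamma$ is finite, $[Q]$ is the image of every sufficiently small neighborhood of $1$ in $Q$. This construction preserves inclusions and commutes with conjugation by $\Gamma$. Moreover,
\begin{equation}\label{eq:germ}
[Q]=[Q_1]\cdots[Q_r]\quad\text{if multiplication }Q_1\times\dots\times Q_r\to Q\text{ is a homeomorphism.}
\end{equation}

\paragraph{The data.} We apply Theorem \ref{thm:generic}, using the notation of \S\ref{sec:local} over $A$. Let $\cO$ be the set of pairs $(gL_F,F)$ with $g\in G(A)$ and $F\in\Sigma$. Order it by $(gL_{F'},F')\leq(gL_F,F)$ for $F'\leq F$. For $x=(gL_F,F)$, set
\begin{itemize}
\item $d(x)=\dim F$;
\item $\cF_x=\{(gL_K,K):K\subset\operatorname{span}F\}$;
\item $U_x=gU_Fg^{-1}$ and $N_x=\{u\in U_x\cap G_{s_0}:\rho(u)\in[U_x]\}$.
\end{itemize}
These do not depend on $g$, because $L_F$ normalizes $U_F$ and lies in $L_K$ whenever $K\subset\operatorname{span}F$. They are equivariant and increase with $x$. We have $N_0=1$, and the image of $N_x$ in $\overline\Gamma$ is $[U_x]$.

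\paragraph{Assumption 1.} The poset $\cO_{>x}$ is the face poset of a regular cell complex whose cells are simplices. Its augmented chain complex is the complex of Theorem \ref{thm:opp} for the group $L_F$, with degrees lowered by $\dim F+1$. This gives the required vanishing.

\paragraph{Assumption 2.} The faces of $\Sigma$ contained in $\operatorname{span}F$ form a simplicial fan on that space.

\paragraph{Assumption 3.} The group $N_x$ embeds in the nilpotent group $U_x$. For $u_1,\dots,u_\nu\in N_x$, the matrix $(u_1-1)\cdots(u_\nu-1)$ vanishes over $A$, because $U_F$ acts trivially on the quotients of a weight filtration of $A^\nu$. Its entries lie in $s_0R$, so it vanishes over $R$. Thus $N_x$ acts nilpotently on $R^\nu$, and hence on $M$.

\paragraph{Assumption 4.} Let $y,z\in\cF_x$. The decomposition $U_{KF}=U_K\rtimes(L_K\cap U_F)$ and \eqref{eq:germ} give $[U_{yz}]=[U_y][U']$ for a subgroup $U'\subset U_z$. If $p'$ is the average over $[U']$, then $p_{yz}=p_yp'$ and $p'p_z=p_z$. Hence $p_{yz}p_z=p_yp_z$.

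\paragraph{Assumption 5.} Let $y=(gL_F,F)$ with $F\neq0$, and let $\Delta_y$ be the subgroup of $\overline\Gamma$ generated by $[U_y]$ and $[U_{-y}]$. We must show that $V^{\Delta_y}=0$. Put $X_\alpha=gx_\alpha(A)g^{-1}$. We claim that
\begin{equation}\label{eq:delta}
\Delta_y=\langle[X_\alpha]:\alpha\in\Phi\rangle.
\end{equation}
The argument is a familiar one; compare \cite{PS}. By \eqref{eq:germ}, $\Delta_y$ is generated by the $[X_\alpha]$ with $\alpha(F)\neq0$. So consider a root $\gamma$ vanishing on $F$.

The set of roots not vanishing on $F$ is stable under reflection in the other roots. So every root either lies in its span or is orthogonal to it. By irreducibility this set spans, and it therefore contains a root $\delta$ not orthogonal to $\gamma$. The roots in the plane of $\gamma$ and $\delta$ form a system of type $A_2$, $B_2$ or $G_2$, in which only $\pm\gamma$ vanish on $F$.

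The Weyl group of this system is transitive on roots of each length. So the system has a base $\alpha,\beta$ with $|\alpha|\geq|\beta|$ such that $\gamma=\alpha+j\beta$ for some $j\geq1$. In Chevalley's formula for $[x_\alpha(a),x_\beta(b)]$, the factor belonging to $\gamma$ is $x_\gamma(\pm ab^j)$. All other factors belong to roots different from $\pm\gamma$, and they tend to $1$ as $a,b\to0$. Take $b=s$ and $a\in sR$, with $s$ sufficiently divisible. Conjugating the formula by $g$ and applying $\rho$, we find that $\Delta_y$ contains the image of $gx_\gamma(s^{j+1}R)g^{-1}$. This is a neighborhood of $1$ in $X_\gamma$, so $[X_\gamma]\subset\Delta_y$, proving \eqref{eq:delta}.

Comparable nonzero elements of $\cO$ have a common representative $g$, so by \eqref{eq:delta} they have the same $\Delta_y$. Since $n\geq2$, assumption 1 shows that $\cO_{>0}$ is connected. Thus $\Delta_y$ is independent of $y$, and is consequently normal in $\overline\Gamma$. Taking $g=1$ in \eqref{eq:delta}, we see that it contains the images of all the $x_\alpha(sR)$ for some $s\notin\mm$. So it is nontrivial, by the choice of $\mm$. As $V$ is an irreducible and faithful representation of $\overline\Gamma$, we get $V^{\Delta_y}=0$.

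All five assumptions hold, and Theorem \ref{thm:generic} completes the proof.
\end{proof}

\section{Borel stability}\label{sec:borel}

\begin{theorem}\label{thm:borel}
Let $R$ be a commutative ring and $M$ an admissible module. Let $\Lambda\subset G(R)$ be a subgroup of finite index such that $G(R)^+$ acts transitively on $G(R)/\Lambda$. Then
\[\HH_m(\Lambda;M)\longrightarrow\HH_m(G(R);M)\]
is an isomorphism for $m<n$. In particular, this holds for $\Lambda=G(R,\aaa)$ whenever $R/\aaa$ is finite.
\end{theorem}

\begin{proof}
By Shapiro's lemma, the map is induced by the augmentation $\Q[G(R)/\Lambda]\otimes M\to M$, which is split. By transitivity, the kernel of $\mathbb C[G(R)/\Lambda]\to\mathbb C$ has no nonzero $G(R)^+$-invariant vectors. It is therefore a direct sum of representations to which Theorem \ref{thm:vanish} applies. This proves the first statement.

A finite commutative ring is a product of local rings, so $G(R/\aaa)$ is generated by root elements \cite{Abe}. Hence $G(R)^+$ surjects onto $G(R/\aaa)$, which gives the second statement.
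\end{proof}

If $G(R)=G(R)^+$, the theorem applies to every subgroup of finite index. This is the case for $R=\Z[x_1,\dots,x_d]$ when $G=\SL_{n+1}$ \cite{Suslin} or $G=\Sp_{2n}$ \cite{GMV}.

\begin{corollary}\label{cor:stab}
Let $R$ be a commutative ring of finite unitary stable rank $k$, and let $R/\aaa$ be finite. Put $c=0$ if $R$ is a principal ideal domain, and $c=2k+2$ otherwise. Then for $n\geq2$ the map
\[\HH_m(\Sp_{2n}(R,\aaa);\Q)\longrightarrow\HH_m(\Sp_{2n+2}(R,\aaa);\Q)\]
is surjective for $2n\geq3m+c$ and bijective for $2n\geq3m+c+2$.
\end{corollary}

\begin{proof}
Sierra and Wahl \cite[Theorem A]{SW} prove these ranges for the integral homology of the full groups $\Sp_{2n}(R)$. In either range $m<n$, so Theorem \ref{thm:borel} identifies the two maps rationally.
\end{proof}

The isomorphism range here contains $n\geq\frac32m+k+2$. For the same map, \cite[Theorem 4.4]{Cohen} requires $n\geq2m+k+4$.

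Finally, we show that Theorem \ref{thm:borel} cannot be extended to degree $n$. For $\SL_{n+1}(\Z)$ this follows from the flat cycles of Avramidi and Nguyen-Phan \cite{ANP}. We adapt their idea to buildings.

\begin{theorem}\label{thm:sharp}
Let $R=\F_q[t]$ with $q>n$. Then $\HH_n(G(R);\Q)=0$, but $\HH_n(G(R,\aaa);\Q)\neq0$ for some nonzero ideal $\aaa$.
\end{theorem}

\begin{proof}
Let $k_\infty=\F_q((1/t))$. The group $G(R)$ acts on the contractible $n$-dimensional Bruhat--Tits building $\mathcal B$ of $G(k_\infty)$, preserving types and with finite stabilizers. So $\HH_*(\Lambda;\Q)=\HH_*(\Lambda\backslash\mathcal B;\Q)$ for every $\Lambda\subset G(R)$. By Soul\'e's theorem \cite{Soule}, $G(R)\backslash\mathcal B$ is a sector, and so is contractible. This gives the first assertion.

We next find a subgroup $Z\cong\Z^n$ of $G(R)$ that is a cocompact lattice in a split maximal torus $T'$ of $G(k_\infty)$. By the Borel--de Siebenthal classification, $\Phi$ has a closed subsystem of rank $n$ with all components of type $A$. (For $\Sp_{2n}$, take the long roots.) So it suffices to treat $\SL_r$ with $2\leq r\leq n+1$.

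Choose distinct $c_1,\dots,c_r\in\F_q$, and put $f(x)=\prod_i(x-c_it)-1$. By Hensel's lemma, $f$ has roots $\xi_1,\dots,\xi_r\in k_\infty$ with
\[|\xi_j-c_it|=|t|\quad(i\neq j),\qquad|\xi_j-c_jt|=|t|^{1-r}.\]
Multiplication by $(x-c_it)^2$ on $R[x]/(f)\cong R^r$ has determinant $1$. These operators are simultaneously diagonalizable over $k_\infty$. The displayed absolute values show that those with $i<r$ generate the required lattice.

The group $Z$ acts freely and cocompactly, by translations, on the apartment $\cA$ of $T'$. It contains a regular element $z$, whose centralizer is $T'$. Fix a chamber $\sigma\subset\cA$. The set of $g\in G(R)$ with $g\sigma\subset\cA$ is a finite union of cosets $Zg_j$. Choose $\aaa\neq0$ so that each $g_j\notin T'$ fails to commute with $z$ modulo $\aaa$. Then $\Lambda=G(R,\aaa)$ is disjoint from the corresponding cosets. So every $g\in\Lambda$ with $g\sigma\subset\cA$ lies in $T'$, and preserves the orientation of $\cA$.

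The fundamental cycle of the torus $(Z\cap\Lambda)\backslash\cA$ therefore maps to an $n$-cycle of $\Lambda\backslash\mathcal B$ in which the image of $\sigma$ has nonzero coefficient. Since $\Lambda\backslash\mathcal B$ has dimension $n$, this cycle is not a boundary.
\end{proof}

\end{document}
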